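# Conformal Invariance of Spin Correlations in Non-Planar Ising Ferromagnets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the critical Ising ferromagnet on $\mathbb Z^2$ with nearest and next-nearest neighbor couplings, and films made of finitely many such layers. For all values of the couplings, we show that the spin correlations converge to those of the Ising conformal field theory. In particular the two-point function has exponent $1/4$. We also show that the central charge is $1/2$. The proof is not perturbative: it derives the behavior of the bulk from that of the spins on a free boundary.

## 1. Ising model and universality

The scaling limit of the critical two-dimensional Ising model is expected to be conformally invariant, and to be the same for all short-range ferromagnetic interactions.

For the nearest-neighbor model, conformal invariance is a theorem. Chelkak and Smirnov [CS] proved it for fermionic observables. Hongler and Kytölä [HK] treated interfaces in the presence of a free boundary by computing boundary spin correlations. Bulk spin correlations were obtained in [CHI, Du]. These proofs start from exact lattice identities, which fail when edges cross or when two layers are coupled.

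Beyond planarity there are two kinds of results. The first concerns sufficiently weak perturbations of the nearest-neighbor model. Renormalization gives the energy correlations [GGM, AGG], the central charge [GM] and the boundary spin correlations [CGG]. Recent preprints treat bulk spin correlations and interfaces [OA].

The second kind has no smallness assumption. Aizenman, Duminil-Copin, Tassion and Warzel [ADTW] showed that the boundary correlations of critical finite-range ferromagnets are asymptotically Pfaffians of the two-point function. They do not identify that function, or any bulk correlation.

In this paper we identify the bulk scaling limit for two classical non-planar families, at arbitrary coupling. As in [HK], the central objects are the spins on a free boundary. We show that in the scaling limit they generate the whole Hilbert space of a strip, and then express the bulk spin in terms of them. The main results we rely on are:

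- the sharpness of the phase transition [DT];
- the equality of the free and plus states on even observables [Ra];
- the scaling limit of the nearest-neighbor model [CHI, Du], which serves only to recognize the limit once it is known to be model-independent.

## 2. Main result

### 2.1. Statement of the main theorem

Fix $J\ge0$, $J_\perp>0$ and an integer $p\ge1$. A site is a pair (position, layer) in $\mathbb Z^2\times\mathbb Z/p\mathbb Z$. Within a layer, sites at distance $1$ have coupling $1$, and sites at distance $\sqrt2$ have coupling $J$. Sites with the same position in neighboring layers have coupling $J_\perp$. For $p=1$ this is the next-nearest-neighbor model. For $J=0$ and $J_\perp=1$ it is a periodic film of the three-dimensional model.

Let $\langle\cdot\rangle$ be the infinite-volume free state at $\beta_c$. Write $\sigma_z$ for the spin at $z\in\mathbb Z^2\subset\mathbb C$ in layer $0$.

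**Theorem 1.** *Let $k$ be even and let $z_1,\dots,z_k\in\mathbb C$ have distinct real parts. If $z_i^L\in\mathbb Z^2$ and $z_i^L/L\to z_i$ as $L\to\infty$, then*
$$
\frac{\langle\sigma_{z_1^L}\cdots\sigma_{z_k^L}\rangle}{\langle\sigma_0\sigma_L\rangle^{k/2}}\longrightarrow
\Big(2^{-k/2}\sum_{\substack{\eta\in\{\pm1\}^k\\ \sum\eta_i=0}}\ \prod_{i<j}|z_i-z_j|^{\eta_i\eta_j/2}\Big)^{1/2}.
$$
*In particular the limit is Möbius covariant, and $\langle\sigma_0\sigma_z\rangle=|z|^{-1/4+o(1)}$.*

The second theorem confirms the finite-size predictions of conformal field theory [BCN] with central charge $1/2$.

**Theorem 2.** *The largest eigenvalue $\lambda_M$ of the transfer matrix on a ring of even length $M$ satisfies*
$$\log\lambda_M=fM+\frac{\pi}{12M}+o(1/M),$$
*where $f$ is the bulk pressure. On a strip of even width $N$ with free boundary conditions, the energy gaps of the transfer matrix, multiplied by $N$, converge with multiplicities to the finite sums of distinct numbers $\pi(j+\frac12)$, $j\ge0$.*

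*Remark.* We obtain no rate of convergence, and we do not show that the slowly varying function $L^{1/4}\langle\sigma_0\sigma_L\rangle$ has a limit. Longer-range interactions are not covered, because we use that no edge jumps over a lattice line.

### 2.2. Graphs and transfer matrices

Geometric words refer to positions. Edges are drawn as segments, and two subgraphs *cross* if their drawings meet. We use the following graphs:

- the box $\Lambda_N=[-N,N]^2$ and the strip $\mathbb S_N=\mathbb Z\times[0,N]$;
- the cylinder $\mathbb C_{M,N}$, which is the quotient of $\mathbb S_N$ with horizontal period $M$;
- the torus $\mathbb T_{M,N}$;
- *tubes*, which are periodic in one direction and infinite in the other.

Boundary conditions are free. The integers $M,N$ are even, and "dyadic" means a power of $2$. Constants $c,C$ may depend on the model.

Let $T_M$ be the symmetric transfer matrix on a ring of length $M$. Let $T'_M$ be its *twisted* version, in which the couplings across a seam change sign. Let $V_N$ be the symmetric horizontal transfer matrix of $\mathbb S_N$, with largest eigenvalue $\mu_N$. The spin flip is denoted by $\Pi$. For a boundary vector $\omega$ we have
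$$Z(\mathbb C_{M,N})=\operatorname{Tr}V_N^M=\langle\omega,T_M^N\omega\rangle .$$
Let $\zeta_M(N)$ be $Z(\mathbb C_{M,N})/\lambda_M^N$ divided by its limit as $N\to\infty$. It decreases to $1$.

### 2.3. Classical inputs

We use the Griffiths inequalities freely. They imply that moving a spin by a bounded distance changes a correlation by a bounded factor. We also use the Gaussian inequality, which bounds a correlation by the sum over pairings of products of two-point functions, and the Messager–Miracle-Solé (MMS) monotonicity. In addition we need the following facts.

- For $\beta<\beta_c$, the plus magnetization at the center of $\Lambda_N$ decays exponentially. At $\beta_c$ we have the Simon–Lieb bound $\sum_{x\in\partial\Lambda_N}\langle\sigma_0\sigma_x\rangle_{\Lambda_N}\ge c$ [DT].
- The free state is the average of the plus and minus states [Ra].
- For $J=0$ and $p=1$, Theorem 1 holds [CHI, Du], and so does the first part of Theorem 2 [FF].
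- Suppose $H\subset G$ is cut out by lattice lines that are mirrors of reflection symmetries $\theta$ of $G$. For $A\subset H$,
$$0\le\langle\sigma_A\rangle_G-\langle\sigma_A\rangle_H\le\sum_\theta\sum_{x\in A}\langle\sigma_A\sigma_x\sigma_{\theta x}\rangle_G .\tag{2.1}$$
This follows from the folded currents of [ADTW, DP, A2], as recalled in Section 5.

### 2.4. Features of the proof

- The switching lemma is applied to double covers. This relates different sizes and bounds the spectra of transfer matrices.
- A Perron–Frobenius argument in two copies of the model shows that no low-energy state is invisible from the boundary.
- The boundary propagator is determined by comparing the two transfer matrices of a cylinder. No lattice Cauchy–Riemann equation is available.

### 2.5. Structure of the paper

Section 3 deduces Theorems 1 and 2 from two a priori estimates and a key theorem about boundary spins. Section 4 splits the key theorem into four propositions. Section 5 collects facts about random currents. The a priori estimates are proved in Sections 6 and 7, and the four propositions in Sections 8–10.

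## 3. Proof of the main result

### 3.1. Precompactness

**Proposition 3.** *Let $M,N,t$ be even.*

1. *We have $\operatorname{Tr}(T'_M/\lambda_M)^t\le\operatorname{Tr}(T_M/\lambda_M)^t\le C^{1+M/t}$. For $t\ge M$, the second trace is at most $1+Ce^{-ct/M}$.*
2. *The same two upper bounds hold for $\operatorname{Tr}(V_N/\mu_N)^t$, with $N$ in place of $M$. The norm of $V_N$ on odd functions is at least $\mu_Ne^{-C/N}$.*
3. *There is $K_0$ such that $\zeta_M(N)\le1+Ce^{-cN/M}\le2$ for $N\ge K_0M$.*
4. *On $\mathbb C_{M,N}$ or $\mathbb T_{M,N}$, the correlation $\langle\sigma_x\sigma_y\rangle$ is comparable to $\sum_j\langle\sigma_x\sigma_{y+jM}\rangle$ in the covering strip or tube. The constants depend only on an upper bound for $N/M$.*

Write $\sigma_x$ and $\sigma'_x$ for the spins at $(x,0)$ and $(x,N)$. Set
$$G_N(x)=\langle\sigma_0\sigma_x\rangle_{\mathbb S_N},\qquad F_N(x)=\langle\sigma_0\sigma'_x\rangle_{\mathbb S_N},\qquad B_N=\sum_{x\text{ even}}F_N(x).$$
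Call a dyadic $L$ *regular* if $B_N\le(L/N)^3B_L$ for all dyadic $N\le L$. Put $g=B_L/L$.

**Proposition 4.** *We have $cN^{-2}\le B_N\le C$, and $B_{N'}\le CB_N$ for $N\le N'\le4N$. In particular there are infinitely many regular $L$. If $L$ is regular and $N/L$ stays in a compact subset of $(0,\infty)$, then*
$$B_N\asymp B_L,\qquad F_N(x)\le Cg\,e^{-c|x|/L},\qquad G_N(x)\le Cg\,(L/|x|)^4e^{-c|x|/L}.$$

Fix a sequence of regular $L$ and a free ultrafilter on it. All limits are taken along this ultrafilter.

For $n>0$ put $N=2\lfloor nL/2\rfloor$ and write $|V_N|/\mu_N=e^{-H/L}$. Choose a real eigenbasis of $V_N$ made of even and odd functions, ordered by energy. Let $\mathcal H_n$ be the Hilbert space spanned by the basis vectors whose energy has a finite limit. It carries $H$ and $\Pi$, and $e^{-tH}$ is trace class. The ground state $\Omega$ is simple, the gap is at least $c/n$, and some odd state has energy at most $C/n$.

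Consider lattice operators $O$ such that $e^{-tH}Oe^{-tH}$ has bounded Hilbert–Schmidt norm for each $t>0$. Their matrix elements converge and define a form on the span of the eigenvectors. We write $O(z)=e^{-zH}Oe^{zH}$. Vacuum expectations and traces of time-ordered products converge, locally uniformly at distinct times. They are the limits of correlations on strips and cylinders.

For a spin, the squared Hilbert–Schmidt norm is a cylinder two-point function times a bounded trace. So by Propositions 3 and 4, the construction applies to $\sigma_0/\sqrt g$ and $\sigma'_0/\sqrt g$. Call the limits $\phi$ and $\phi'$. Let $G_n,F_n$ be the limits of $G_N(\cdot L)/g$ and $F_N(\cdot L)/g$ along even sites, and set
$$b_n(k)=\int_{\mathbb R}e^{ikx}F_n(x)\,dx.$$

### 3.2. The boundary fermion

The following key theorem is the heart of the paper.

**Theorem 5.** *All large dyadic $L$ are regular. For each ultrafilter there are $B>0$ and a concave function $\tau=\tau(n)\asymp n$ with the following property. The space $\mathcal H_n$ is the fermionic Fock space of modes $c_0,c_1,\dots$, the operator $\Pi$ is its parity, and*
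$$H=\frac\pi\tau\sum_j(j+\tfrac12)c_j^*c_j,\qquad \phi=\sqrt{\frac B\tau}\sum_j(c_j+c_j^*),\qquad i\Pi\phi'=\phi(i\tau),\qquad b_n(k)=\frac{B}{\cosh\tau k}.$$

We also use a formula that is established along the way, in Section 8. Let $M/L\to\ell$, and let $k$ be an odd multiple of $\pi/\ell$. Put
$$v_k=\frac2{L\sqrt g}\sum_{0\le x<M,\ x\text{ even}}e^{ikx/L}\sigma_x\omega',$$
where $\omega'$ is the twisted boundary vector. Then
$$\lim\ \langle v_k,(T'_M)^Nv_k\rangle/Z(\mathbb C_{M,N})=\ell\,b_n(k).\tag{3.1}$$

### 3.3. A priori estimates for the bulk spin

For dyadic $N\ge8$ let $m_N=\langle\sigma_0\sigma_{N/4}\rangle_{\mathbb T_{N,N}}$. The Simon–Lieb bound and MMS give $m_N\ge c/N$.

Let $G$ be $\mathbb T_{8N,8N}$ or the tube of circumference $8N$. By MMS and Proposition 3(4), two-point functions in $G$ at distance at least $N/4$ are at most $Cm_N$. In particular $m_{2N}\le Cm_N$, by the same comparison. For $A\subset\Lambda_{N/2}$, inequality (2.1) and the Gaussian inequality give
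$$0\le\langle\sigma_A\rangle_G-\langle\sigma_A\rangle_{\Lambda_N}\le Cm_N\Big(\max_{x\ne y\in A}\langle\sigma_x\sigma_y\rangle_G\Big)^{|A|/2-1}.\tag{3.2}$$
Since $G$ contains $\Lambda_{2N}$, this bound can be summed over dyadic scales.

For a large integer $K$, let $s_N$ be the correlation of the spins at $(0,KN)$ and $(N/4,KN)$ in $\mathbb C_{N,2KN}$. We claim that $s_N\asymp m_N$.

Let $U$ be the two-point function of the vertical tube of circumference $N$. By Proposition 3, $U(x,y)\le Cm_Ne^{-c|y|/N}$ for $|y|\ge N/4$, and $\sum_jU(N/4,jN)\asymp m_N$. By MMS the term $j=0$ is the largest, so it is comparable to $m_N$. By (2.1) it differs from $s_N$ by at most $Cm_Ne^{-cK}$. This proves the claim.

For now we restrict to dyadic $L$ such that
$$s_N\le(L/N)^{3/2}s_L\quad\text{for all dyadic }N\le L.\tag{3.3}$$
There are infinitely many such $L$, since $s_N\ge c/N$.

By (3.2), two-point functions at distance $xL\le L$, in strips and cylinders of size comparable to $L$, are at most $Cs_Lx^{-3/2}$. So for $0<y<n$, a spin at height $yL+o(L)$ divided by $\sqrt{s_L}$ has a limit $\sigma_n(y)$. This is an odd form on $\mathcal H_n$. A spin in an odd column gives the same form conjugated by $\operatorname{sgn}V_N$, and everything below applies to it unchanged.

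Two strips contain a common macroscopic box around the marked heights. Hence (3.2) also gives:

$(\ast)$ *As $x\to0$, the functions $\langle\Omega,\sigma_n(y)e^{-xH}\sigma_n(y)\Omega\rangle$ for different $(n,y)$ differ by $O(1)$.*

### 3.4. Locality

Fix $(n,y)$ and write $\sigma=\sigma_n(y)$. Put $W(z)=\phi(z)\sigma$ for $\Re z<0$ and $W(z)=\sigma\phi(z)$ for $\Re z>0$.

The short-distance exponents of the two-point functions of $\phi$ and $\sigma$ are at most $1$ and $3/2$. By Cauchy–Schwarz, $e^{-\epsilon H}W(z)e^{-\epsilon H}$ has trace norm $O(|\Re z|^{-5/4})$ for each $\epsilon>0$. So $W$ has distributional boundary values on both sides of the imaginary axis.

**Lemma 6.** *The two boundary values are equal on $|\Im z|<\tau(2y)/2$. They are opposite on $|\Im z-\tau(n)|<\tau(2n-2y)/2$.*

*Proof.* Take $y'<y$ and $\ell<\min(y',n-y')/K_0$. Let $X$ be a product of an even number of fields $\phi'$ at distinct times in $(0,\ell)$. Let $u(x)$ be the twisted correlation of $\phi(x)$, $\sigma$ and $X$ on the cylinder of circumference $\ell$, normalized by the untwisted partition function. It is antiperiodic. For small real $x$ it is proportional to $\operatorname{Tr}(\Pi e^{-\ell H}W(x)X)$.

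Cut the cylinder along the row $Y=\lfloor y'L\rfloor$. Up to normalization, the $k$-th Fourier coefficient of $u$ is the scalar product of $(T'_M)^Yv_k$ with a vector that describes the upper part.

The squared norm of that vector is an unnormalized twisted correlation on $\mathbb C_{M,2N-2Y}$. It is bounded by the untwisted one, and hence by $CZ(\mathbb C_{M,2N-2Y})$, by the Gaussian inequality. Moreover, Proposition 3(3) gives
$$Z(\mathbb C_{M,2Y})\,Z(\mathbb C_{M,2N-2Y})\le4Z(\mathbb C_{M,N})^2.$$
So (3.1) yields
$$|\hat u(k)|\le C\,b_{2y'}(k)^{1/2}\le Ce^{-\tau(2y')|k|/2}.$$
The same Cauchy–Schwarz inequality shows that the lattice versions of $u$ are uniformly bounded, so their Fourier coefficients do converge to those of $u$.

Thus $u$ is holomorphic in $|\Im z|<\tau(2y')/2$. Let $\Delta$ be the jump of $W$, tested against a smooth function supported in that interval. Then $\operatorname{Tr}(\Pi e^{-\ell H}\Delta X)=0$.

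By varying the times, we may replace $X$ by any even monomial in the $c_j,c_j^*$. Conjugation by $e^{-\ell H/2}$ multiplies such a monomial by a scalar, and these monomials span a weakly dense set of even operators. Hence $\Delta=0$. Letting $y'\uparrow y$ proves the first assertion.

By symmetry, $\phi'(it)$ commutes with $\sigma$ for $|t|<\tau(2n-2y)/2$. Since $\phi(i\tau)=i\Pi\phi'$ and $\sigma$ is odd, this is the second assertion. ∎

The next lemma is a version of the characterization of the spin by its action on fermions, due to Sato, Miwa and Jimbo (see [Pa]).

**Lemma 7.** *Suppose $\sigma\ne0$. Then $\tau(2y)+\tau(2n-2y)=2\tau(n)$. In the Fock basis, $\sigma$ is a positive multiple of a form $\Sigma_\alpha$ that depends only on $\alpha=\tau(2y)/(2\tau(n))$. Its two-point function is unbounded near $0$.*

*Proof.* By concavity, $\tau(2y)+\tau(2n-2y)\le2\tau(n)$. We first show that equality holds, and in fact that $\tau$ is linear.

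Fix $\ell$ and an odd multiple $k>0$ of $\pi/\ell$. For $n\ge K_0\ell$, formula (3.1) shows that $\zeta(n)b_n(k)$ is a Dirichlet series in $n$ with nonnegative coefficients, where $\zeta(n)=\lim\zeta_M(N)$. Its exponents are limiting energies of $T'_M$, and different $k$ use orthogonal eigenvectors. The function $\zeta(n)$ is also a Dirichlet series, with constant term $1$.

We use this for $k=\pi/\ell$. Solving $b_n(k)=B/\cosh\tau k$ shows that $\tau$ is real analytic, and that for large $n$ it is an affine function $vn+\tau_0$ plus a convergent Dirichlet series with positive exponents. If that series is not zero, concavity makes its leading term $-\kappa e^{-\delta n}$, with $\kappa,\delta>0$.

Now let $\ell\to0$, keep $k=\pi/\ell$, and put $n=\delta^{-1}\log k+s$. By Proposition 3(3), after division by a constant,
$$e^{kvs}\zeta(n)b_n(k)\longrightarrow\exp(\kappa e^{-\delta s})\qquad\text{for all real }s.$$
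The limit is the Laplace transform of a measure with an atom at each point of $\delta\mathbb N$. So for every $r$ and all small $\ell$, there are at least $r$ energies below $kv+r\delta\le2\pi v/\ell$. Proposition 3(1) bounds the number of such energies independently of $\ell$, a contradiction. Hence $\tau$ is affine, and $\tau\asymp n$ gives
$$\tau(n)=vn,\qquad\alpha=y/n.\tag{3.4}$$

Let $R(z)=(\cosh(\pi z/\tau)-\cos\pi\alpha)^{1/2}$. By Lemma 6, every matrix element of $RW$ is $2i\tau$-periodic and holomorphic away from the points $z_0\equiv\pm i\alpha\tau$. Subharmonicity on small annuli turns our bound on $W$ into $RW=O(|z-z_0|^{-3/4})$. The singularities are therefore removable.

We claim that an odd form with these properties and with $\langle\Omega,c_0\sigma\Omega\rangle=0$ vanishes. Let $r$ be odd, and suppose that the matrix elements between Fock states with fewer than $r$ particles in total are zero. Take two states with $r-1$ particles in total. Between them, $W$ decays like $e^{-\pi|\Re z|/2\tau}$ at both ends, so $RW$ is constant.

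If $r=1$, this constant is zero by assumption. For $r\ge3$, we have shown that an $r$-particle matrix element, as a function of the mode of any one particle, is proportional to the coefficient sequence of $1/R$. It is also antisymmetric in two particles on the same side, so it vanishes. This proves the claim.

Thus $\sigma$ is unique up to a scalar. We normalize $\Sigma_\alpha$ by $\langle\Omega,c_0\Sigma_\alpha\Omega\rangle=1$. The scalar is positive by Griffiths' inequality. Finally, $\langle\Omega,W\Omega\rangle$ is a nonzero multiple of $1/R$, which is not square integrable on the imaginary axis. So the one-particle part of the two-point function diverges at $0$. ∎

### 3.5. Identification of the scaling limit

*Proof of Theorem 1.* By the choice of $s_L$, the form $\sigma_{2K}(K)$ is not zero. By $(\ast)$ and Lemma 7, no $\sigma_n(y)$ is zero. Thus $\sigma_n(y)=c(n,y)\Sigma_{y/n}$, and its two-point function is $c(n,y)^2U_{y/n}(x/vn)$, where $U_\alpha$ does not depend on the model.

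Apply this first to the nearest-neighbor model. By (2.1) in the plane, its strip two-point function divided by $\langle\sigma_0\sigma_L\rangle$ has a limit $x^{-1/4}+O(1)$. Hence $U_\alpha(x)\sim u_\alpha^2x^{-1/4}$ as $x\to0$, for some $u_\alpha>0$.

For a general model, $(\ast)$ now forces
$$c(n,y)=\kappa\,u_{y/n}^{-1}(vn)^{-1/8}$$
with a single constant $\kappa>0$. So the limiting $k$-point functions on strips and cylinders are $\kappa^k$ times model-independent functions of the points $x_i+ivy_i$, of the height $vn$ and of the circumference. These functions are homogeneous of degree $-k/8$.

In particular $s_{2L}/s_L\to2^{-1/4}$ along every ultrafilter. So if a large $L$ satisfies (3.3), then $2L$ does too. Hence (3.3) holds for all large dyadic $L$, and
$$\sum_{N\ge nL,\ N\text{ dyadic}}m_N\le Cn^{-1/8}m_L\qquad(n\ge1).$$
By (3.2), the limits of the plane correlations are then the $n\to\infty$ limits of those in the middle of the strip.

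Compare with the nearest-neighbor model, and call its constant $v_0$. The limit in Theorem 1 is the stated expression evaluated at the points $x_j+i(v/v_0)y_j$. The two-point functions at $(L,2L)$ and $(2L,L)$ are equal by symmetry, so $v=v_0$.

The limit therefore does not depend on the ultrafilter. A non-dyadic $L$ is treated by using the nearest dyadic scale. ∎

*Proof of Theorem 2.* Let $M/L\to\ell$ and $q_j=e^{-\pi\ell(j+1/2)/vn}$. Theorem 5 gives
$$\lim\log\frac{Z(\mathbb C_{2M,N})}{Z(\mathbb C_{M,N})^2}=\sum_j\log\frac{1+q_j^2}{(1+q_j)^2}=-\frac{\pi vn}{8\ell}+o(n)\qquad(n\to\infty).$$
Compare the heights $n$ and $2n$ using Proposition 3(3). This gives $\log\lambda_{2M}-2\log\lambda_M\sim-\pi v/8M$.

Since $v=v_0$ at all scales, summing over successive doublings gives $\log\lambda_M-fM\sim\pi v_0/12M$. The nearest-neighbor value shows that $v_0=1$. The statement on strips is then contained in Theorem 5. ∎

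## 4. Proof of the key theorem: four ingredients

Put $\gamma=\phi$ and $\gamma'=i\Pi\phi'$. For a form $O$, let $O_e$ be its component that raises the energy by $e$. It maps each eigenspace to a single eigenspace, so components can be multiplied. Write
$$G_n(x)=\sum_{\varepsilon>0}w(\varepsilon)e^{-\varepsilon|x|},\qquad F_n(x)=\sum_{\varepsilon>0}w'(\varepsilon)e^{-\varepsilon|x|},\qquad|w'|\le w.$$
Let $\varepsilon_0<\varepsilon_1<\cdots$ be the energies with $w(\varepsilon)>0$, and put $w_j=w(\varepsilon_j)$.

**Proposition 8.** *All anticommutators of components of $\gamma$ and $\gamma'$ are scalars.*

**Proposition 9.** *There are infinitely many $\varepsilon_j$, and $w'(\varepsilon_j)=(-1)^jw_j$. The function $1/b_n$ is entire, and $b_n$ decays faster than any power on $\mathbb R$.*

Put $c_j=\gamma_{-\varepsilon_j}/\sqrt{w_j}$. These operators satisfy the canonical anticommutation relations, and
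$$\gamma'=\sum_j\sqrt{w_j}\,(-1)^j(ic_j-ic_j^*).$$
Hence $\mathcal H_n$ is the tensor product of their Fock space with $\mathcal R=\bigcap_j\ker c_j$.

**Proposition 10.** *The space $\mathcal R$ is spanned by $\Omega$.*

**Proposition 11.** *We have $b_n(k)=B/\cosh\tau(n)k$, where $B$ does not depend on $n$ and $\tau$ is concave.*

*Proof of Theorem 5.* The poles of $b_n$ give $\varepsilon_j=\pi(j+\frac12)/\tau$ and $w_j=B/\tau$. By Proposition 10, $\varepsilon_0$ is the lowest odd energy, so $\tau\asymp n$.

Moreover $\lim B_{2L}/B_L=b_2(0)/b_1(0)=1$ along every ultrafilter on the regular scales. So $2L$ is regular whenever $L$ is regular and large. ∎

## 5. Random currents and coverings

A current $\mathbf n$ is a multigraph, with weight $\prod_e(\beta J_e)^{\mathbf n_e}/\mathbf n_e!$. Its sources are its vertices of odd degree. Let $Z(A)$ be the total weight of the currents with source set $A$, and let $\mathbf P^A$ be the corresponding law. Then $\langle\sigma_A\rangle=Z(A)/Z$, where $Z=Z(\emptyset)$. For two independent currents we write $\mathbf m=\mathbf n_1+\mathbf n_2$.

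On a cylinder or torus, let $h(\mathbf n)$ and $v(\mathbf n)$ be the parities of the numbers of edges crossing a vertical and a horizontal seam. For $\chi\in\{h,v,h+v\}$, let $Z^\chi(A)$ be the sum with the extra sign $(-1)^{\chi(\mathbf n)}$. This is the twisted partition function. Put $R_\chi=Z^\chi/Z$.

All identities below come from one counting principle. Let $\tilde G\to G$ be a map of graphs that is at most two-to-one. Summing over the currents on $\tilde G$ that project to $\mathbf m$ amounts to counting the lifts of the edges of $\mathbf m$, with the weight of $\mathbf m$. The lifts with prescribed sources form an affine space over $\mathbb Z/2$, possibly empty. Two lifts differ on a set of doubly covered edges that has even degree at each doubly covered vertex.

When $\tilde G$ is the disjoint union of $G$ and a subgraph $H$, this is the switching lemma. Given $\mathbf m$, a sourceless $\mathbf n_2$ on $H$ is uniform on the cycle space of $\mathbf m\cap H$. It follows that
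$$R_\chi(H)=\mathbf P_G^\emptyset\otimes\mathbf P^\emptyset_H(\mathbf m\text{ has no $\chi$-odd cycle in }H),\tag{5.1}$$
$$\langle\sigma_A\rangle_G\,\mathbf P^A_G(\text{the clusters of $A$ lie in }H)\le\langle\sigma_A\rangle_H.\tag{5.2}$$

The ratio $R_\chi$ is also the FK probability that there is no $\chi$-odd cycle, so it decreases with the couplings. Exploring clusters one at a time, we get
$$\mathbf P^A(\text{at least $j$ sourceless clusters contain a $\chi$-odd cycle})\le(1-R_\chi)^j.\tag{5.3}$$

**Lemma 12.** *Let $\tilde G$ be the double cover of $G$ defined by $\chi$.*

1. *$Z(\tilde G)/Z(G)^2$ is the probability that all clusters of $\mathbf m$ are $\chi$-even. It lies in $[R_\chi,1]$.*
2. *Fix a lift of $x$, and let $\tilde y$ run over the two lifts of $y$. Then $\sum_{\tilde y}Z_{\tilde G}(x,\tilde y)/(Z(x,y)Z)$ is the $\mathbf P^{xy}\otimes\mathbf P^\emptyset$-probability that all sourceless clusters are $\chi$-even. It lies in $[R_\chi,1]$.*
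3. *Let $\chi=h$ and $\epsilon\in\{0,1\}$. Then*
$$Z^{h+\epsilon v}(\tilde G)=Z^2\,\mathbf E\big[(-1)^{\mathrm w(\mathbf m)+\epsilon v(\mathbf m)};\ \mathbf m\text{ has no $h$-odd cycle}\big],$$
*where $\mathrm w$ is half the total horizontal winding number, modulo $2$. In particular $Z^h(\tilde G)\le ZZ^h$.*

*Proof.* Describe a lift by the set $\mathbf k$ of edges whose first endpoint is on the first sheet, all seam edges being oriented in the same direction. The source constraint prescribes the odd vertices of $\mathbf k$. Modulo $2$, they are the second endpoints of the seam edges together with the sources on the first sheet.

This can be solved exactly when each cluster contains an even number of such points. The number of solutions is then the size of the cycle space, as it is for two copies of $G$. This proves the two identities. The lower bounds follow from (5.1), after conditioning on the cluster of $x$ in (2).

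In (3), the sign $(-1)^h$ of a lift is $(-1)^{h(\mathbf k)}$. It averages to zero if there is an odd cycle, and equals $(-1)^{\mathrm w}$ otherwise. ∎

**Lemma 13.**

1. *If $\theta$ is a reflection of $G$ in lattice lines, then $\langle\sigma_A\rangle\mathbf P^A(x\leftrightarrow\text{mirror})\le\langle\sigma_A\sigma_x\sigma_{\theta x}\rangle$.*
2. *On $\mathbb T_{M,2N}$, the rows $0$ and $N$ are disconnected with $\mathbf P^\emptyset$-probability at least $R_v$.*
3. *$Z(\mathbb C_{M,3N})\ge Z^v(\mathbb T_{M,2N})\,Z(\mathbb C_{M,N})$.*

*Proof.* Fold the graph along the mirror. Changing sheets along a path from $x$ to the mirror adds sources at $x$ and $\theta x$. This gives (1), and together with (5.2) it gives (2.1).

Changing sheets along a path between the rows $0$ and $N$ changes $v$. So $R_v$ is the probability that the folded current contains no such path, which gives (2).

For (3), wrap $\mathbb C_{M,3N}$ around $\mathbb T_{M,2N}$, so that the slab of rows $0,\dots,N$ is covered twice. Compare with a pair $(\mathbf n_1,\mathbf n_2)$ on the torus and on the slab. The two affine spaces of lifts have the same direction.

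The first one is nonempty if $\mathbf n_1$ does not cross the slab. Indeed, we can put the slab components of $\mathbf n_1$ that touch row $0$ on the upper sheet, and all other slab edges on the lower sheet. Now apply (2). ∎

The next lemma is the mechanism of emergent planarity of [ADTW].

**Lemma 14.** *For every $\epsilon>0$ there are $R,\delta>0$ with the following property. Let $|\beta-\beta_c|<\delta$, and let a torus or cylinder contain a copy of $\Lambda_R$ in its interior. Fix two paths from $\Lambda_2$ to $\partial\Lambda_R$. With probability at least $1-\epsilon$, a sourceless current connects them inside $\Lambda_R$.*

*Proof.* The local laws of the support and of the odd part of the current are determined by even correlations. These lie between their free and plus values in $\Lambda_R$. By [Ra] and compactness, it suffices to show that the infinite-volume current at $\beta_c$ almost surely connects two given infinite paths.

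Its odd part has either an infinite cluster or infinitely many clusters surrounding the origin. This follows from [ADTW, Theorem 1.3] if $p=1$, and is proved in Appendix A in general.

The support is insertion tolerant and mixing [ADS]. So in the first case it has a unique infinite cluster, which meets any given infinite set.

In the second case, infinitely many disjoint odd circuits cross both paths. Given the odd part, the other edges are present independently with positive probability. So some circuit is joined to both paths. ∎

## 6. Transfer matrix estimates

We prove Proposition 3 in five steps.

### 6.1. Square tori

Let $\Gamma_0=M\mathbb Z^2$, let $\Gamma_1$ be spanned by $(M,\pm M)$, and let $\Gamma_{j+2}=2\Gamma_j$. Each torus $\mathbb Z^2/\Gamma_j$ is a square, and we define $h,v$ relative to its own sides. The next torus is its double cover for $h+v$. Put $r_j=R_h=R_v$ and $q_j=Z_{j+1}/Z_j^2$. Let $r_*=10^{-4}$.

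*Claim.* If $M$ is large, $\beta$ is close to $\beta_c$ and $r_j\ge r_*$, then $q_j\ge1/20$.

If $R_{h+v}\ge1/10$, this follows from Lemma 12. Otherwise each of the classes $(h,v)=(1,0)$ and $(0,1)$ has probability at least $9/40$. So with probability at least $1/10$, the sum $\mathbf m$ has class $(1,1)$. On this event, either all clusters are $(h+v)$-even, or two clusters have different nonzero classes.

In the latter case, with conditional probability at least $1/16$, the current $\mathbf n_1$ has the same classes on these two clusters. Then $\mathbf n_1$ has two homologically nontrivial clusters that cross and are not joined by $\mathbf n_2$. By (5.3) the number of nontrivial clusters of $\mathbf n_1$ is tight. So Lemma 14 makes this event arbitrarily unlikely, which proves the claim.

The model is reflection positive in lattice lines and in diagonals through sites. Indeed, the only edges that cross a diagonal mirror join a site to its image. So the transfer matrix over a period of one of our tori has nonnegative spectrum, also with a twist perpendicular to the mirror.

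Double the torus in the first direction using Lemma 12(3), and then in the second direction using $\operatorname{Tr}A^2\le(\operatorname{Tr}A)^2$. This gives
$$r_{j+2}\le r_j^2/(q_j^2q_{j+1}).$$

Let $\beta_j=\sup\{\beta:r_j\ge r_*\}$. By sharpness, $\beta_j\ge\beta_c-o(1)$ as the size of the torus grows. Suppose that $\beta_j\le\min(\beta_{j+1},\beta_c)$. At $\beta_j$ the claim gives $r_{j+2}\le8000\,r_*^2<r_*$, so $\beta_{j+2}<\beta_j$.

Thus, once $\min(\beta_j,\beta_{j+1})$ is below $\beta_c$, it never increases again. This is incompatible with $\liminf\beta_j\ge\beta_c$. So $r_0,r_1\ge r_*$ at $\beta_c$ for all large $M$, and
$$R_h(\mathbb T_{M,M})\ge c,\qquad Z(\mathbb T_{2M,2M})\ge c\,Z(\mathbb T_{M,M})^4.\tag{6.1}$$

### 6.2. Traces

Iterating Lemma 12(1) gives $Z(\mathbb T_{M,N})\ge e^{fMN}$, and hence $\lambda_M\ge e^{fM}$. Iterating (6.1) gives $Z(\mathbb T_{M,M})\le Ce^{fM^2}$. So for $t\le M$,
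$$\operatorname{Tr}T_M^t=\operatorname{Tr}T_t^M\le(\operatorname{Tr}T_t^t)^{M/t}\le C^{M/t}\lambda_M^t.$$
The twisted trace is smaller, since $Z^h\le Z$.

By (6.1), $\operatorname{Tr}(T'_M)^M\ge c\lambda_M^M$. Together with the trace bound at $t\approx M/2$, this gives $\|T'_M\|\ge\lambda_Me^{-C/M}$. Therefore
$$R_h(\mathbb T_{M,N})\ge ce^{-CN/M}\qquad(N\ge M).\tag{6.2}$$

### 6.3. The gap

On large tori, we claim that the following event has probability $o(1)$: $\mathbf m$ has no $h$-odd cycle, and $(\mathrm w,v)(\mathbf m)=(1,0)$.

Given such an $\mathbf m$, the current $\mathbf n_1$ has the same class with probability at least $1/4$. Decompose it into cycles and lift them to the horizontal double cover. There are two cases.

- Some lifted cycle has class $(1,0)$ modulo $2$. In the plane it unwinds to a curve with a period $d$, and $d/2$ represents the deck transformation. A periodic curve meets its translate by $d/2$, since both span the same strip. So the cycle crosses its image under the deck transformation.
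- Two lifted cycles have classes $(1,1)$ and $(0,1)$. Then the first crosses both the second and its image.

In either case $\mathbf n_1$ determines at most two crossing points at which local connections create an $h$-odd cycle. Lemma 14 proves the claim.

Summing Lemma 12(3) over $\epsilon$, we get
$$(Z^h+Z^{h+v})(\mathbb T_{2M,N})=\big(ZZ^h+Z^vZ^{h+v}+o(1)Z^2\big)(\mathbb T_{M,N}).$$
Divide by $\lambda_N^{2M}$ and let $M/N\to t$. By the trace bounds, along a subsequence the normalized $Z,Z^v,Z^h,Z^{h+v}$ converge to Dirichlet series $z,z',u,u'$ in $t$, with integer coefficients. They satisfy
$$u(2t)+u'(2t)=z(t)u(t)+z'(t)u'(t).$$
Here $z\ge1$, and $u(1)>0$ by (6.1). Also $0\le u'\le\min(u,z')$, since inserting $\Pi$ decreases the trace of a positive matrix.

It follows that $u(2t)\ge u(t)/2$, so $u$ does not decay exponentially. Hence $u(\infty)\ge1$. Since $z'(\infty)\ge u'(\infty)\ge0$ are integers, we have $z'(\infty)u'(\infty)\ge u'(\infty)$. The identity at $t=\infty$ then forces $z(\infty)=1$.

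So no excited eigenvalue has vanishing rescaled energy, and the gap of $T_N$ is at least $c/N$. With Section 6.2 this proves (1). It also gives
$$R_h(\mathbb T_{M,N})\ge1-Ce^{-cM/N}\qquad(M\ge N).\tag{6.3}$$

### 6.4. Free boundaries

A cylinder is a subgraph of any taller torus with the same circumference. So $R_h(\mathbb C_{M,N})$ is at least $ce^{-CN/M}$ and at least $1-Ce^{-cM/N}$. By Lemma 12(1),
$$\operatorname{Tr}(V_N/\mu_N)^M\le Z(\mathbb C_{M,N})^2/Z(\mathbb C_{2M,N})\le1/R_h(\mathbb C_{M,N}).$$
This gives the trace bounds in (2).

Lemma 13(3) gives
$$\zeta_M(3N)\ge\zeta_M(N)\operatorname{Tr}\big(\Pi(T_M/\lambda_M)^{2N}\big)\ge\zeta_M(N)(1-Ce^{-cN/M}).$$
Iterating this inequality proves (3).

For (4), apply Lemma 12(1) and (2) to the successive horizontal double covers. The constants are controlled by the product of their ratios $R_h$. On cylinders this product is bounded below by the estimates just given. On tori we use (6.2) and (6.3). In the remaining range $N\le M\le CN$, we use that $Z^h(\mathbb T_{M,N})\ge\|T'_M\|^N\ge c\lambda_M^N$.

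### 6.5. The lowest odd state

Let $\pi(M,N)$ be the probability that the current on $\mathbb T_{M,N}$ is $v$-odd. It is the fraction of $\operatorname{Tr}T_M^N$ carried by odd functions. Squaring this part of the trace, or projecting from a double cover, gives
$$\pi(M,2N)\le\pi(M,N)^2\frac{Z(\mathbb T_{M,N})^2}{Z(\mathbb T_{M,2N})},\qquad\pi(2M,N)\le2\pi(M,N)\frac{Z(\mathbb T_{M,N})^2}{Z(\mathbb T_{2M,N})}.$$
By (6.1), $\pi(2M,2M)\le C\pi(M,M)^2$.

If some $\pi(M,M)$ were small, it would decay exponentially in the size along dyadic multiples. The corresponding tubes would then have a uniformly bounded correlation length. By Griffiths' inequalities so would all strips, and hence the plane. This contradicts the Simon–Lieb bound, so $\pi(M,M)\ge c$.

The first inequality and Lemma 12 also give $\pi(M,2N)\le\pi(M,N)$ whenever $\pi(M,N)\le1/4$. Hence $\pi(KN,N)\ge c$, uniformly in dyadic $K$.

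For $K$ large, (6.3) and Lemma 13(2) show that two opposite columns of $\mathbb T_{KN,N}$ are connected with probability at most $c/2$. So with probability at least $c/4$, some $v$-odd cycle avoids a given column. By (5.1) and a rotation, $R_h(\mathbb C_{M,N})\le1-c/4$ whenever $N\ge KM$.

Thus the odd part of $\operatorname{Tr}V_N^M$ is at least $c\mu_N^M/8$ for $M\approx N/K$. The trace bound at $M/2$ now gives the last assertion of (2). ∎

## 7. A priori estimates on the boundary

We prove Proposition 4. By the Simon–Lieb bound, the center of $\Lambda_{N/2}$ has correlation at least $c/N$ with some site of the top side, and with the mirror image of that site. So $B_N\ge cN^{-2}$.

### 7.1. Changing the height

Take $M\approx N/K_0$ and $N'\ge N$. Consider the correlation between the two sides of $\mathbb C_{M,N'}$, restricted to even sites.

Its Fourier coefficients, multiplied by $\zeta_M(N')$, have the form $\langle u_k,(T_M/\lambda_M)^{N'}u_k\rangle$. The vectors $u_k$ lie in distinct eigenspaces of the translation by $2$. Let $\theta_k$ be the norm of $T_M/\lambda_M$ on the eigenspace of $u_k$, so that $\sum_k\theta_k^t\le\operatorname{Tr}(T_M/\lambda_M)^t$.

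The $k$-th coefficient at height $N'$ is at most $2\theta_k^{N'-N}$ times the zeroth coefficient at height $N$. By Proposition 3(4),
$$B_{N'}\le CB_N\quad(N\le N'\le4N),\qquad\sup F_{N'}\le CB_N/N\quad(2N\le N'\le4N).\tag{7.1}$$

The zeroth coefficient times $\zeta_M$ is log-convex in the height. If $L$ is regular, then $B_{L/2}\le8B_L$. Log-convexity and (7.1) then give $B_N\asymp B_L$ for $N\asymp L$.

### 7.2. Spins on the same side

Inequality (2.1) gives
$$G_{2N}-G_N\le2F_{2N}.\tag{7.2}$$
By the gap, there is an even $K$ such that $G_N(2KN)\le2^{-5}G_N(KN)$. Hence
$$G_{2N}(2KN)\le CB_N/N+2^{-5}G_N(KN).$$
Iterate this and use the gap again. For dyadic $N$ and $x\ge KN$ we get
$$G_N(x)\le Ce^{-cx/N}\sum_{N'\le N,\ N'\text{ dyadic}}(N'/N)^5B_{N'}/N'.\tag{7.3}$$
The same bound holds for $F_N$, by Cauchy–Schwarz.

For smaller $x$, sum (7.2) over dyadic heights down to a height of order $x/K$, and use (7.1) and (7.3). At regular scales this gives the stated bounds on $F_N$ and $G_N$.

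### 7.3. Boundedness of $B_N$

Adding a row to $\mathbb S_N$ increases correlations at least as much as adding some fixed coupling $t_0>0$ to each top edge. To see this, split each new site and its vertical coupling in two, and delete the other new couplings except the horizontal ones.

For the strip with extra coupling $t$, the switching lemma gives Ginibre's inequality
$$\langle\sigma_0\sigma_x;\sigma'_u\sigma'_{u+1}\rangle\ge F(u)F(u+1-x)-F(u+1)F(u-x).$$
So $\partial_tG(x)\ge(F*F)(x-1)-(F*F)(x+1)$. Multiplying by $x$ and summing over $x>0$ gives
$$B_N^2\le C\sum_{x>0}x\,(G_{N+2}-G_N)(x).$$
Sum this over the even heights between a dyadic $N$ and $2N$. By (7.1)–(7.3),
$$NB_{2N}^2\le C\sum_{x>0}xF_{2N}(x)\le CN\max_{N'\le2N}B_{N'}.$$
Hence $B_N$ is bounded. ∎

## 8. Emergent anticommutation relations

### 8.1. Avoided crossings on a cylinder

Let $M,N\asymp L$ with $4\mid M$. Let $A$ consist of two or four boundary sites of $\mathbb C_{M,N}$, at mutual distances of order $L$.

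Call a cluster of $\mathbf n_1$ *essential* if it contains a source or an $h$-odd cycle. Let $\mathcal B$ be the event that a cluster of $\mathbf n_1$ with a source crosses another essential cluster, without being connected to it in $\mathbf m$.

**Lemma 15.** $\langle\sigma_A\rangle\,\mathbf P^A\otimes\mathbf P^\emptyset(\mathcal B)=o(g^{|A|/2})$.

*Proof.* By (5.3), the number of essential clusters is tight. Choose one crossing point for each pair that crosses. Lemma 14 handles the points at distance more than $R$ from the boundary, with an error that tends to $0$ as $R\to\infty$.

For the other points we use a tree bound, as in [A1]. There are sites $u,u'$, at bounded distance from each other and from the boundary, such that $u$ is connected to a source $x$ and $u'$ lies in another cluster $\mathcal C$ of $\mathbf m$.

Condition on $\mathcal C$ and apply the switching lemma in its complement. The weight is at most $\langle\sigma_x\sigma_u\rangle\langle\sigma_{A\setminus\mathcal C}\sigma_x\sigma_u\rangle$ times the weight of the event for $\mathcal C$.

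If $\mathcal C$ contains two sources $y,y'$, the latter weight is at most $\langle\sigma_y\sigma_{u'}\rangle\langle\sigma_{u'}\sigma_{y'}\rangle$. Otherwise the $\mathbf n_1$-cluster of $u'$ winds around the cylinder, and Lemma 13(1) bounds that weight by $\langle\sigma_{u'}\sigma_{u'+M/2}\rangle$.

By the Gaussian inequality, we obtain products of $|A|/2+2$ two-point functions. At most one of them is at short distance. Distinguish whether $u$ is within $\delta L$ of $A$. The sum over $u,u'$ is then at most
$$C_R\,g^{|A|/2}\,(\delta Lg+C_\delta Lg^2).$$
Since $Lg=B_L\le C$ and $\delta$ is arbitrary, the lemma follows. ∎

### 8.2. Three identities

First take four bottom sites in cyclic order. By switching,
$$ZZ(1234)-Z(12)Z(34)+Z(13)Z(24)-Z(14)Z(23)$$
is twice the weight of the event that $\{1,3\}$ and $\{2,4\}$ lie in two distinct clusters. This event implies $\mathcal B$. So the limiting four-point function of $\phi$ on the cylinder is a Pfaffian. The same holds for $\phi'$.

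Next take $x_1<x_2$ on the bottom and $y_1<y_2$ on the top, all between two copies of the seam. The difference $ZZ(x_1x_2y_1y_2)-Z(x_1x_2)Z(y_1y_2)$ is the weight of the event $x_1\not\leftrightarrow x_2$. The determinant $\det[Z^h(x_iy_j)]$ is the weight of the same event, counted with $(-1)^{h(\mathbf m)}$ times the sign of the pairing.

Suppose this product of signs is negative. With conditional probability at least $1/2$, it is still negative when $\mathbf m$ is replaced by $\mathbf n_1$. But it is positive for two non-crossing paths together with even cycles. So either the two paths cross, or $\mathbf n_1$ has an odd cycle, which crosses both. In both cases $\mathcal B$ occurs.

Thus in the limit, with $F^h=\lim Z^h(xy)/(gZ)$,
$$\operatorname{Cov}\big(\phi(x_1)\phi(x_2),\,\phi'(y_1)\phi'(y_2)\big)=\det[F^h(x_i,y_j)].\tag{8.1}$$

Finally take $x$ on the bottom and $y$ on the top. If a sourceless cluster of $\mathbf m$ is odd, then $\mathbf n_1$ is odd on it with probability $1/2$, and then $\mathcal B$ occurs. So Lemma 12(2) gives, for the limiting traces at circumferences $\ell$ and $2\ell$,
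$$Z_{2\ell}(x,y)+Z_{2\ell}(x,y+\ell)=Z_\ell(x,y)Z_\ell.\tag{8.2}$$

### 8.3. Proof of Proposition 8

Consider the state $\langle\cdot\rangle_\ell=\operatorname{Tr}(e^{-\ell H}\,\cdot)/\operatorname{Tr}e^{-\ell H}$. A twist inserts $\Pi$ in the trace. So the fermionic time-ordered expectation of $\gamma(x)\gamma'(y)$ is $-iF^h(x,y)$. The first two identities above are therefore the fermionic Wick rule for four fields $\gamma$, for four fields $\gamma'$, and for two of each in any order.

Both sides of this rule are absolutely convergent Dirichlet series in the times. So the rule holds for the energy components. If $X$ is an anticommutator of two components, it gives $\langle X^*X\rangle_\ell=|\langle X\rangle_\ell|^2$. The state is faithful, so $X$ is a scalar. ∎

### 8.4. Consequences

The scalars can be computed in the vacuum. Cyclicity of the trace then gives the method of images:
$$\langle\phi(0)\phi(x)\rangle_\ell=\sum_j(-1)^j\operatorname{sgn}(x+j\ell)\,G_n(x+j\ell)\qquad(0<x<\ell),\tag{8.3}$$
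$$F^h(x,y)=\sum_j(-1)^jF_n(y-x+j\ell),\qquad Z_\ell(x,y)=Z^h_\ell\sum_jF_n(y-x+j\ell).\tag{8.4}$$

The first formula in (8.4) is (3.1). Let $k$ be an odd multiple of $\pi/\ell$. Then (3.1) shows that $\zeta(n)b_n(k)$ is log-convex and nonincreasing for $n\ge K_0\ell$, where $\zeta(n)=\lim\zeta_M(N)\in[1,2]$. As in Section 7.1, for $n'>n\ge K_0\ell$,
$$0\le b_{n'}(k)\le2\theta_k^{\,n'-n}b_n(k),\qquad\theta_k\le1,\qquad\sum_k\theta_k^{\,t}<\infty\ \text{ for all }t>0.\tag{8.5}$$

## 9. Positivity in the doubled system

### 9.1. A cone and a Dirac field

Take two copies $\sigma,\tilde\sigma$ of the strip. Following Ginibre [Gi], use the variables $\sigma$ and $\xi=\sigma\tilde\sigma$. Given $\xi$, the couplings $J_{uv}(1+\xi_u\xi_v)$ are ferromagnetic. So in the orthogonal basis $\mathbf 1_{\xi=\xi_0}\sigma_S$, the following operators have nonnegative entries:

- the transfer matrix $V_N\otimes V_N$;
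- the multiplications by $\sigma_u\pm\tilde\sigma_u$;
- the flip $1\otimes\Pi$.

The total parity $P=\Pi\otimes\Pi$ is diagonal in this basis.

This order structure passes to the real space $\mathcal K=\mathcal H_n\otimes\mathcal H_n$. Indeed, the ultraproduct of the lattice spaces is a Hilbert lattice. In it, $\mathcal K$ is the set of $u$ such that $\|e^{-tH}u\|\to\|u\|$ as $t\to0$. Since $|e^{-tH}u|\le e^{-tH}|u|$, this set is a closed sublattice. By Kakutani's theorem [LT, Theorem 1.b.2], it is an $L^2$ space.

On this space $e^{-tH}$ is compact, self-adjoint and positivity preserving. By Perron–Frobenius theory, $\mathcal K$ splits into irreducible blocks with disjoint supports. Each block has a definite parity, and a ground state that is strictly positive on it. We will often use the following fact: *the lowest-energy component of a positive vector is positive.*

The forms
$$\psi=\tfrac12\big(\phi\otimes1+(1\otimes\phi)P\big),\qquad\psi^*,\qquad\psi'=\tfrac12(1\otimes\Pi)(\phi'\otimes1-1\otimes\phi')$$
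preserve positivity, once they are placed between factors $e^{-tH}$.

Put $\gamma_1=\gamma\otimes1$ and $\gamma_2=-i\Pi\otimes\gamma\Pi$, and define $\gamma'_1,\gamma'_2$ in the same way. These are two anticommuting copies of $(\gamma,\gamma')$. We have $\psi=\frac12(\gamma_1+i\gamma_2)$ and $\tilde\psi:=\psi'P=\frac i2(\gamma_1'+i\gamma'_2)$. So, up to adjoints, the only nonzero anticommutators are
$$\{\psi_e^*,\psi_e\}=\{\tilde\psi_e^*,\tilde\psi_e\}=\tfrac12w(|e|),\qquad\{\psi_e^*,\tilde\psi_e\}=\tfrac12\operatorname{sgn}(e)\,w'(|e|),$$
where $\psi_e^*$ denotes the adjoint of $\psi_e$.

### 9.2. Proof of Proposition 9

Let $x_1<\dots<x_r$ and $y_1<\dots<y_r$ be distinct. The time-ordered vacuum expectation of the $\psi^*(x_i)$ and the $\psi'(y_j)$ is nonnegative. By Wick's rule it equals $2^{-r}\det[F_n(x_i-y_j)]$, since the factors $P$ cancel the fermionic signs. This is the analogue of the total positivity of planar models [Li, GP].

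By Proposition 4, $F_n$ is integrable and nonzero. Schoenberg's theorem [Sc] describes the nonzero integrable functions whose translation kernel is totally positive. For an even function it says that
$$1/b_n(k)=Ce^{\kappa k^2}\prod_j(1+k^2/\delta_j^2),\qquad\kappa\ge0,\qquad\sum_j\delta_j^{-2}<\infty.$$

If $w'$ had finite support, $b_n$ would be rational. But by (8.5), every positive power of $b_n$ is summable along an arithmetic progression. So $w'$ has infinite support. The product is therefore infinite, and $b_n$ decays faster than any power.

Now fill the levels $\varepsilon_0,\varepsilon_1,\dots$ in order, starting from the vacuum. At each step we take the lowest component of $\psi$ applied to the current vector, so the vectors remain positive.

Suppose $\varepsilon$ is the first level with $|w'(\varepsilon)|<w(\varepsilon)$, and let $\Psi$ be the vector obtained after applying $\psi_\varepsilon$. Then $\Psi'=\tilde\psi_\varepsilon P\Psi$ is nonzero and positive, and has the opposite parity. The nonnegative expectations of $\psi^*(0)\psi'(x)$ in $\Psi$ and $\Psi'$ are multiples, with opposite signs, of
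$$\sum_{\varepsilon'>\varepsilon}w'(\varepsilon')e^{-\varepsilon'x}.$$
So $w'$ has finite support, a contradiction. Thus $|w'|=w$.

After $j$ steps we have $P=(-1)^j$. The vectors $\psi_{\varepsilon_j}\Psi$ and $\tilde\psi_{\varepsilon_j}P\Psi$ are both positive, and they differ by the factor $(-1)^jw'(\varepsilon_j)/w_j$. This factor is therefore $1$. ∎

### 9.3. Proof of Proposition 10

Put $e_j=\varepsilon_j$ and $e_{-1-j}=-\varepsilon_j$ for $j\ge0$, and let $a_j=\psi_{e_j}$. Then
$$\psi=\sum_{j\in\mathbb Z}a_j,\qquad\psi'=\sum_{j\in\mathbb Z}(-1)^ja_jP.$$
We say that $a_j$ fills the level $j$ and raises the *charge* by one, the charge of $\mathcal R\otimes\mathcal R$ being zero. A *sea* of charge $q$ is a vector in which exactly the levels $j<q$ are filled.

Vectors of charge $q$ have energy at least $E_q=\sum_{0\le j<|q|}\varepsilon_j$. Note that $E_{q+1}-E_q\to\infty$ as $q\to\infty$. Below, all eigenvectors are taken with a definite parity.

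*Step 1: a positive eigenvector of pure charge $q$ has $P=(-1)^q$.*

For a sea $\Psi$, the lowest components of $\psi\Psi$ and $\psi'\Psi$ are $a_q\Psi$ and $(-1)^qa_qP\Psi$. Both are positive, which gives the claim.

In general, repeatedly apply the $a_j$ with the least $j$ that gives a nonzero result. This preserves positivity and the value of $(-1)^qP$. The indices $j$ increase strictly, and all levels up to the last one used are filled. So we reach a sea after finitely many steps.

*Step 2: the largest charge $q$ present in a positive eigenvector $\Psi$ satisfies $P=(-1)^q$.*

Let $E$ be the energy of $\Psi$. For every large $r$, some product of $r$ operators $a_j^*$ maps the charge-$q$ part of $\Psi$ to a nonzero sea. This sea has energy at most $E_{q-r}+E$. So for suitable positive times, the positive vector
$$e^{-t_1H}\psi^*\cdots e^{-t_rH}\psi^*\Psi$$
has a component of energy at most $E_{q-r}+E$. For large $r$ this is less than $E_{q-r-1}$. The lowest component therefore has pure charge $q-r$, and Step 1 applies.

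*Step 3: $\mathcal R$ has no odd state.*

Suppose it has one, of energy $E$. Take $q$ so large that $E_q+E<E_{q+1}$. Over this state in the first copy and the vacuum in the second, form the seas $u_\pm$ of charges $\pm q$. They have energy $E_q+E$ and parity $(-1)^{q+1}$.

For suitable times, a product $A$ of $2q$ fields $\psi^*$ satisfies $\langle u_-,Au_+\rangle\ne0$. So $A$ links a block that meets $u_+$ to a block that meets $u_-$. Since $A$ preserves positivity, the ground states $\Psi_\pm$ of these blocks satisfy $\langle\Psi_-,A\Psi_+\rangle>0$.

Both ground states have energy less than $E_{q+1}$, so their charges lie in $[-q,q]$. As $A$ lowers the charge by $2q$, the largest charge in $\Psi_+$ must be $q$. But its parity is $(-1)^{q+1}$, which contradicts Step 2.

*Step 4: conclusion.*

Let $z(\ell)=\operatorname{Tr}_{\mathcal R}e^{-\ell H}$. By Step 3,
$$Z_\ell=z(\ell)\prod_j(1+e^{-\ell\varepsilon_j}),\qquad Z^h_\ell=z(\ell)\prod_j(1-e^{-\ell\varepsilon_j}).$$
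Equations (8.2) and (8.4) give $Z^h_{2\ell}=Z^h_\ell Z_\ell$. So $z(2\ell)=z(\ell)^2$, and $\dim\mathcal R=1$. ∎

## 10. Computation of the boundary propagator

We prove Proposition 11. The use of growth bounds for entire functions is in the spirit of the proof of the local Borg–Marchenko theorem in [Be].

### 10.1. A Cauchy–Schwarz inequality

Let $n'>n\ge K_0\ell$. Let $O$ be a function of the bottom spins of the cylinder, and let $O'$ be its mirror image on the top. Write $\mathbb E_N$ for the expectation at height $N$, and put $u=(O-\mathbb E_NO)\omega$.

Since $\langle u,T^N\omega\rangle=0$, we have
$$\langle u,T^{N'}\omega\rangle=\big\langle T^{N/2}u,\,(T^{N'-N}-\lambda^{N'-N})T^{N/2}\omega\big\rangle.$$
Cauchy–Schwarz and Proposition 3(3) give
$$(\mathbb E_{N'}O-\mathbb E_NO)^2\le Ce^{-cn/\ell}\operatorname{Cov}_N(O,O').$$

Take $O=\iint_{0<x_1<x_2<\ell}\varphi(x_1,x_2)\,\phi(x_1)\phi(x_2)$, with $\varphi$ vanishing near coincident points, and pass to the limit. By (8.1), the covariance is the integral of a bounded kernel. The left side involves the difference of the two-point functions, which is nonnegative by Griffiths' inequalities. So $G_{n'}-G_n$ is integrable, and the inequality extends to all bounded $\varphi$.

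Choose $\varphi=\sin k(x_2-x_1)$ with $k=\pi/\ell$. By (8.1) and (8.4), the covariance is $(\ell b_n(k)/2)^2$.

Define $a_n(k)=2\int_0^\infty\sin(kx)G_n(x)\,dx$. Here finitely many Taylor terms of the sine are subtracted near $0$, and we fix the polynomial ambiguity so that differences $a_{n'}-a_n$ are given by the convergent integrals. By (8.3), the difference of expectations is $\ell(a_{n'}-a_n)(k)/2$. Therefore
$$|a_{n'}(k)-a_n(k)|\le Ce^{-cnk}\,b_n(k)\qquad(n'>n,\ k\ge C/n).\tag{10.1}$$

### 10.2. A quadratic relation

Let $\mathcal N$ be the field of meromorphic functions that are quotients of bounded holomorphic functions in each of the half-planes $\pm\Re k>0$. Krein's theorem (see [dB, Chapter 1]) says that a nonzero entire $u\in\mathcal N$ has finite exponential type, equal to the upper limit of $|k|^{-1}\log|u(k)|$ along the real axis. In particular $u$ cannot decay exponentially in both real directions. If $u$ has polynomial growth on $\mathbb R$, it is a polynomial.

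Up to subtractions and polynomials,
$$a_n=\sum_j\frac{2w_jk}{k^2+\varepsilon_j^2},\qquad b_n=\sum_j\frac{(-1)^j2w_j\varepsilon_j}{k^2+\varepsilon_j^2}.$$
The weights grow at most polynomially, by Proposition 4. So both functions belong to $\mathcal N$. The double poles cancel in $a_n^2+b_n^2$, and $b_n$ has no zero. Hence the vector
$$X_n=(1,\ a_n,\ a_n^2+b_n^2)/b_n$$
has entire components.

Krein's theorem gives $b_n(k)\ge e^{-C_nk}$ for large $k$. By the log-convexity in Section 8.4, locally in $n$ we get
$$|\log b_{n'}(k)-\log b_n(k)|\le C|n'-n|k+C.$$

Take $n_1<n_2<n_3$ within a distance $\delta$ of each other. The determinant of $X_{n_1},X_{n_2},X_{n_3}$ is unchanged when $a_{n_1}$ is subtracted from all the $a_{n_i}$. By (10.1), it is $O(e^{(C\delta-cn_1)|k|})$ on $\mathbb R$. For small $\delta$ it therefore vanishes identically.

No two of the $X_n$ are proportional, since this would force $b_n=\pm b_{n'}$, contrary to (8.5). So the plane spanned by nearby $X_n$ is locally constant, and all the $X_n$ satisfy one linear relation with meromorphic coefficients.

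The coefficient of the third component is not zero. Otherwise $a_n$ would not depend on $n$, whereas its first pole $\varepsilon_0(n)\ge c/n$ does. So there are $\alpha,\beta\in\mathcal N$, independent of $n$, such that
$$a_n^2+b_n^2=2\alpha a_n+\beta.\tag{10.2}$$

### 10.3. Thin strips

For generic real $k$, (10.2) bounds $a_n(k)$ uniformly in $n$. As $n\downarrow0$, the function $G_n$ decreases to $0$, because of the gap. Monotone convergence in $a_1-a_n$ gives $\int_0^1xG_1\,dx<\infty$. So no subtraction is needed. From now on $a_n$ is given by the plain integral, and $a_n\to0$ as $n\to0$.

Since $F_n\le G_n$, we also have $b_n(0)-b_n(k)\to0$. So $\beta$ is a constant, which we write as $B^2$ with $B\ge0$. Then
$$2\alpha=a_n+(b_n^2-B^2)/a_n.$$
The function $a_n/k$ has no zero or pole in $|k|<\varepsilon_0(n)$. Letting $n\to0$, we see that $k\alpha$ is entire. It is even. It is $O(k^2)$ on $\mathbb R$, because $c/k\le a_n\le Ck$ for large $k$. So $k\alpha=m+m'k^2$ for real constants $m,m'$.

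Suppose $\sum_jw_j<\infty$ for some $n$. Then $G_n$ is integrable, which forces $B=0$. So $ka_n$ differs from a polynomial by a rapidly decaying function. But
$$2\sum_jw_j-ka_n=\sum_j\frac{2w_j\varepsilon_j^2}{k^2+\varepsilon_j^2}$$
tends to $0$ and is at least $c/k^2$. This is a contradiction.

So $ka_n\to\infty$, while $a_n=o(k)$. It follows that $m'=0$. It also follows that $B>0$, since otherwise $ka_n\le2m$.

### 10.4. Solution

Divide $a_n$, $b_n$ and $m$ by $B$, so that $a_n^2+b_n^2=1+2ma_n/k$. The functions $D=1/b_n$ and $Y=a_nD/k$ are even, entire and of exponential type. They satisfy
$$(D+mY)^2-E^2Y^2=1,\qquad E^2=k^2+m^2.$$
So $D+mY+EY$ is an entire function of $E$, of exponential type and without zeros. Its values at $\pm E$ have product $1$, and it is positive for large real $E$. It therefore equals $e^{\tau E}$ for some $\tau=\tau(n)>0$, and
$$D=\cosh\tau E-\frac mE\sinh\tau E,\qquad Y=\frac{\sinh\tau E}E.$$

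If $m<0$, then $D$ has no zero for real $E$. So $\varepsilon_0(n)>|m|$ for all $n$. This contradicts the bound $\varepsilon_0(n)\le C/n$, which follows from Propositions 3(2) and 10.

Suppose $m>0$. By (8.5), $\tau$ is strictly increasing, so the formulas give $|a_{n'}-a_n|\asymp e^{-2\tau(n)k}$ as $k\to\infty$. Then (10.1) implies $\tau(n)\ge cn$. Hence $b_n(0)=e^{m\tau(n)}$ grows exponentially in $n$, whereas (7.1) allows only polynomial growth.

So $m=0$. Restoring the normalization, $b_n(k)=B/\cosh\tau(n)k$. Up to a bounded error, $\log b_n(k)$ is convex in $n$. Dividing by $k$ and letting $k\to\infty$ shows that $\tau$ is concave. ∎

## Appendix A: Circuits in layered models

We prove the statement used in Lemma 14.

**Lemma 16.** *Almost surely, the odd part $\eta$ of the infinite-volume sourceless current at $\beta_c$ has an infinite cluster, or infinitely many clusters that surround the origin.*

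*Proof.* Let $\chi(r)=\sum_{z\in\Lambda_r}\langle\sigma_0\sigma_z\rangle$. By the Simon–Lieb bound, $\chi(r)\ge cr$. So $\chi(400r)\ge2\chi(4r)$ for infinitely many $r$. For such $r$, the axial and diagonal MMS inequalities give
$$\langle\sigma_0\sigma_z\rangle\ge c\,\chi(400r)/r^2\qquad(|z|_1\le4r).$$

Fix $K$. Let $S_1$ be the sum of the spins in $(K,r]^2$, normalized so that $\langle S_1^2\rangle=1$. Let $S_2,S_3,S_4$ be its mirror images in the other quadrants. Then $\langle S_1S_3\rangle\ge c$ for large $r$ as above, with $c$ independent of $K$.

Removing $\Lambda_K$ changes the measure by a bounded, even, local density. The plus state is tail trivial, so this changes $\langle S_1S_3\rangle$ by $o(1)$ as $r\to\infty$.

Work in a large box with $\Lambda_K$ removed. Let $Q$ be the kernel of one quadrant, between the spin configurations on its two half-axes. Let $Q_S$ be the same kernel with $S_1$ inserted, and let $Q_-$ be the part of $Q$ acting on odd functions. In terms of Schatten norms,
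$$Z=\|Q\|_4^4,\qquad\|Q_S\|_4^4=Z\langle S_1S_2S_3S_4\rangle\le3Z.$$
Since $Q_S$ exchanges the two parities, Hölder's inequality gives
$$Z\langle S_1S_3\rangle=\operatorname{Tr}(Q_SQ^{\mathsf T}Q_SQ^{\mathsf T})\le2\|Q_S\|_4^2\,\|Q\|_4\,\|Q_-\|_4.$$
So $\|Q_-\|_4^4/Z\ge c$. This ratio is the probability that the current has odd winding around the hole.

The FK configuration can be coupled with $\eta$ so that $\eta$ is its uniform even subgraph [GJ]. By monotonicity, the infinite-volume FK configuration has a cycle of odd winding outside $\Lambda_K$ with probability at least $c$. By tail triviality, it almost surely has such a cycle for every $K$.

Let $\mathcal E$ be the event that the conclusion of the lemma fails. On $\mathcal E$, the total winding parity $s=\pm1$ of $\eta$ is well defined. Add to $\eta$, modulo $2$, an odd FK cycle outside $\Lambda_K$, chosen as a function of the FK configuration. This preserves the law, the event $\mathcal E$ and the restriction to $\Lambda_K$, and it reverses $s$. So $s\mathbf 1_{\mathcal E}$ is orthogonal to all local functions, and $\mathcal E$ has probability zero. ∎
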